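\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\pf}{\noindent{\it Proof:}\ }
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{rem}[defi]{Remark}

\begin{document}

\begin{center}
{\LARGE On the Holomorphic Curvature of Projective}\\[2mm]
{\LARGE Hypersurfaces and Their Complements:}\\[2mm]
{\LARGE The Quadratic Threshold}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\tableofcontents

\section{Introduction}

The classical way to show that a complex manifold is hyperbolic is to find a metric on it whose holomorphic curvature is at most $-1$, and to apply the Ahlfors--Schwarz lemma. The metric need not be Hermitian; any Finsler metric will do. Kobayashi \cite{Ko} asked whether hyperbolicity can always be detected by curvature. The main test cases are projective hypersurfaces and their complements, which he and Zaidenberg \cite{Za} conjectured to be generically hyperbolic from degree $2n+1$ on. This leads to the following question.

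\medskip
{\bf Problem:} {\it For which degrees $d$ do a typical hypersurface $X\subset\PP_n$ and its complement carry metrics of negative holomorphic curvature?}
\medskip

A good deal is now known about hyperbolicity itself. Dethloff, Schumacher and Wong \cite{DSW} treated complements of plane curves with three components by value distribution theory. Recently Guo, Hou and Xie settled the conjecture in dimension two \cite{GHX2}. They also proved that for large $n$ and $d\ge 2n+1$ almost every hypersurface is hyperbolic and has hyperbolic complement \cite[Theorem 1.1]{GHX1}.

Much less is known about curvature. Grauert \cite{Gr} approached complements of plane curves through negatively curved jet metrics; see the discussion in \cite{DSW}. Demailly \cite[\S8]{De} found hyperbolic surfaces without negatively curved Finsler metrics. They are special fibred surfaces, and the obstruction is a very singular algebraic curve. Mohsen \cite{Mo} constructed negatively curved complete intersections of large degree and large codimension. On a smooth hypersurface, metrics of low order cannot be built from jet differentials, since there are none of order less than the dimension \cite{Di}.

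We solve the Problem up to logarithmic factors, where `typical' refers to the Fubini--Study volume on the space of equations. {\it The threshold is quadratic in $n$.} More precisely, Theorem~\ref{MT} states that the following holds outside a set of equations of probability at most $e^{-n}$.

If $d\ge Cn^2\log^2n$, then $X$ carries an explicit Finsler metric of curvature at most $-1$, and $\PP_n\setminus X$ carries a complete one which dominates a multiple of the Fubini--Study metric. If $n\le d\le cn^2/\log^2n$, then neither metric exists, and $X$ does not even carry an upper semicontinuous Finsler metric of nonpositive curvature.

So for large $n$ the Kobayashi conjecture cannot be proved, with any linear degree bound, by constructing Finsler metrics of this kind. We also obtain simply connected hyperbolic manifolds which, together with all their small deformations, have no negatively curved Finsler metric (Corollary~\ref{cor}). For almost all of them Demailly's algebraic obstruction is absent (Remark~\ref{alg}).

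Our second result, Theorem~\ref{MT2}, shows that jet metrics do better. With $k$-jets, negative curvature on $X$ is reached in degree $C_k(n\log n)^{1+1/k}$. Thus jets of an order independent of the dimension bring the exponent as close to one as we wish.

Both halves of Theorem~\ref{MT} come from one formula, Lemma~\ref{formula}. It describes how the Taylor coefficients of the equation along the tangent line of a curve change as the point moves. For the existence part we sum this formula by parts. For the nonexistence part we apply the maximum principle on $\PP(TX)$. The test curves bend in directions which do not affect the first $n/10$ coefficients to first order. Such bending damps the $j$-th coefficient at a rate proportional to $j$, whereas motion along the line mixes neighbouring coefficients at the rate $jd$. This allows a test function whose weights decay exponentially in $j/\sqrt d$, and the argument closes when $n$ exceeds a multiple of $\sqrt d\log d$. The use of the scale $d^{-1/2}$ goes back in this context to \cite{Mo}, and the use of random equations to \cite{GHX1}.

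Section~2 collects facts on Finsler metrics, and section~3 contains the basic formula. Sections~4 and~5 prove nonexistence and existence under explicit inequalities on the equation. Section~6 verifies these inequalities for random equations. The main theorems follow in section~7.

\section{Some Tools from Finsler Geometry}

We write $\Delta=\partial^2/\partial s\,\partial\bar s$, and $\omega$ for the squared Fubini--Study norm on $T\PP_n$.

\begin{defi}
A {\rm Finsler metric} on a complex manifold $Y$ is an upper semicontinuous function $h:TY\to[0,\infty)$, positive off the zero section, with $h(\lambda\xi)=|\lambda|^2h(\xi)$. It has {\rm nonpositive curvature} if $\log h(\gamma')$ is subharmonic for every immersed holomorphic disc $\gamma$. It has {\rm curvature at most $-1$} if moreover $\Delta\log h(\gamma')\ge h(\gamma')$ in the sense of distributions.
\end{defi}

No convexity is assumed. For Hermitian metrics these are, up to normalization, the usual conditions on the holomorphic sectional curvature.

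\medskip
{\bf Ahlfors--Schwarz Lemma} (cf.\ \cite[\S3]{De}). {\it If $h$ has curvature at most $-1$ and $\gamma$ is defined on $|s|<r$, then $h(\gamma'(0))\le 2/r^2$.}
\medskip

For smooth positive functions $h_i$ with sum $h$ one has the inequality of Grauert and Reckziegel \cite{GR}, which expresses the convexity of $\log\sum e^{x_i}$:
\begin{equation}\label{sum}
h\,\Delta\log h\ \ge\ \sum h_i\,\Delta\log h_i .
\end{equation}

Next let $\beta_0,\dots,\beta_{K-1}$ be holomorphic functions with values in a Hermitian space, linearly independent at a given point. Let $\Theta$ send $\sum p_j\beta_j$ to the component of $\sum p_j\beta_j'$ orthogonal to all $\beta_j$. At that point
\begin{equation}\label{wedge}
\Delta\log|\beta_0\wedge\dots\wedge\beta_{K-1}|^2=\|\Theta\|^2 ,
\end{equation}
with the Hilbert--Schmidt norm. To see this, make the $\beta_j$ orthonormal there by a constant linear change.

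The next lemma reduces nonexistence on a complement to nonexistence on the hypersurface.

\begin{lem}\label{boundary}
Let $X\subset\PP_n$ be a smooth hypersurface. Suppose that $\PP_n\setminus X$ has a Finsler metric $h\ge c\,\omega$, $c>0$, of curvature at most $-1$. Then $X$ has a Finsler metric of nonpositive curvature.
\end{lem}

\pf Take local coordinates with $X=\{z_1=0\}$. Say that tangent vectors $\xi_m$ of $\PP_n\setminus X$ {\it approach} a nonzero vector $\xi\in TX$ if $\xi_m\to\xi$ and
\[
\alpha_m:=\frac{dz_1(\xi_m)}{z_{1,m}}=o\bigl(\bigl|\log|z_{1,m}|\bigr|\bigr),
\]
where $z_{1,m}$ is the first coordinate of the base point. This does not depend on the coordinates. Let $h_X(\xi)$ be the supremum of $\limsup h(\xi_m)$ over all such sequences. Then $h_X$ is homogeneous and $h_X\ge c\,\omega$. Diagonal sequences show that $h_X$ is upper semicontinuous and that $h_X(\xi)=\lim h(\xi_m)$ for a suitable sequence. Fix such a sequence.

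Let $\gamma=(0,\gamma_0)$ be an immersed germ in $X$ with $\gamma'(0)=\xi$. Put
\[
\gamma_m(s)=\bigl(z_{1,m}e^{\alpha_ms},\ \gamma_0(s)+p_m+sq_m\bigr),
\]
where $p_m,q_m\to0$ are chosen so that $\gamma_m'(0)=\xi_m$. For large $m$ these are immersions of a fixed disc into $\PP_n\setminus X$, and $\gamma_m'(s)$ approaches $\gamma'(s)$ for each $s$. By the Ahlfors--Schwarz lemma the functions $h(\gamma_m')$ are uniformly bounded on a smaller disc. So $h_X(\xi)$ is finite. By Fatou's lemma the submean inequality at $0$ passes from $\log h(\gamma_m')$ to $\log h_X(\gamma')$. Since the germ was arbitrary, $h_X$ has nonpositive curvature. \qed

\section{Setup and Basic Formulas}

Let $F\ne0$ be a form of degree $d$ on $V=\C^{n+1}$, and $X=\{F=0\}$. Let $T$ be the symmetric multilinear form with $F(x)=T(x^d)$. For orthonormal $x,v\in V$ put $E=\{x,v\}^\perp$ and
\begin{align*}
c_j&=\binom dj^{1/2}T(x^{d-j}v^j), \qquad m_j=|c_j|^2,\\
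\beta_j(e)&=\Bigl(\frac{d!}{(d-1-j)!\,j!}\Bigr)^{1/2}T(x^{d-1-j}v^je)\qquad(e\in V),\\
g_j(e)&=\Bigl(\frac{d!}{2\,(d-1-j)!\,(j-1)!}\Bigr)^{1/2}T(x^{d-1-j}v^{j-1}e^2)\qquad(e\in E).
\end{align*}
These are the normalized Taylor coefficients of $F$ and of its first two derivatives along the line $x+tv$. Each $m_j$ is a real analytic function on $\PP(T\PP_n)$. If $X$ is smooth, then $\PP(TX)=\{c_0=c_1=0\}$. Note that
\begin{equation}\label{gauge}
\beta_j(x)=\sqrt{d-j}\;c_j,\qquad \beta_j(v)=\sqrt{j+1}\;c_{j+1}.
\end{equation}

After a change of parameter, every immersed germ in $\PP_n$ has a lift
\begin{equation}\label{normal}
\gamma(s)=x+sv+\tfrac12s^2a+\cdots ,
\end{equation}
with $a$ and all later coefficients in $E$. From now on Laplacians are taken along such a germ at $s=0$, where $\omega(\gamma')=1$. We have $\Delta\log|\gamma|^2=1$ and $\Delta\log|\gamma\wedge\gamma'|^2=|a|^2$. Since $\omega(\gamma')=|\gamma\wedge\gamma'|^2/|\gamma|^4$,
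\begin{equation}\label{FS}
\Delta\log\omega=|a|^2-2 .
\end{equation}
Put $\mu_j=j(d-j+1)$ and $y_j=\sqrt j\,\beta_{j-1}(a)$, with $y_0=0$.

\begin{lem}\label{formula}
We have
\begin{align}
\Delta m_j&=|\sqrt{\mu_{j+1}}\,c_{j+1}+y_j|^2+\mu_jm_{j-1}-(\mu_j+\mu_{j+1})m_j\nonumber\\
&\qquad-2\sqrt{\mu_j}\,\Re(y_{j-1}\bar c_j)-j|a|^2m_j \label{basic}\\
&=I_{j+1}-I_j+|y_j|^2-j|a|^2m_j ,\label{flux}
\end{align}
where $I_j=\mu_j(m_j-m_{j-1})+2\sqrt{\mu_j}\,\Re(y_{j-1}\bar c_j)$ and $I_0=0$.
\end{lem}

\pf Compute modulo $s^2$ and $\bar s^2$. Orthonormalizing $\gamma,\gamma'$ gives
\[
x_s=(1-\tfrac12|s|^2)x+sv,\qquad v_s=\bigl(1-\tfrac12(1+|a|^2)|s|^2\bigr)v+sa-\bar sx .
\]
Expanding $T(x_s^{d-j}v_s^j)$ we find
\begin{equation}\label{expand}
\begin{split}
c_j(s)=c_j&+s\,(\sqrt{\mu_{j+1}}\,c_{j+1}+y_j)-\bar s\sqrt{\mu_j}\,c_{j-1}\\
&-|s|^2\Bigl[\bigl(\tfrac d2+j(d-j)+\tfrac j2|a|^2\bigr)c_j+\sqrt{\mu_j}\,y_{j-1}\Bigr].
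\end{split}
\end{equation}
As $d+2j(d-j)=\mu_j+\mu_{j+1}$, the coefficient of $|s|^2$ in $|c_j(s)|^2$ is (\ref{basic}). Expanding the square gives (\ref{flux}). \qed

Let $X$ be smooth and $c_0=c_1=0$. The coefficient of $s^2$ in $F(\gamma(s))$ vanishes exactly when
\begin{equation}\label{adm}
y_1=-\sqrt{\mu_2}\,c_2 .
\end{equation}
Since $\beta_0|_E\neq0$, the implicit function theorem shows that every $a\in E$ satisfying (\ref{adm}) comes from a germ in $X$. We call such an $a$ {\it admissible}.

\begin{lem}\label{size}
If $|F|\le M$ on the unit sphere, then for unit vectors $e$
\[
\sum m_j\le(d+1)M^2,\quad \sum|\beta_j(e)|^2\le9d^2M^2,\quad \sum|g_j(e)|^2\le81d^4M^2 .
\]
\end{lem}

\pf Cauchy's estimate with radius $1/d$ gives $|\partial_eF|\le3dM$ and $|\partial^2_eF|\le9d^2M$ on the unit ball. The mean squares of $F$, $\partial_eF$ and $\partial_e^2F$ on the unit sphere of $\C x+\C v$ are the three sums multiplied by $1/(d+1)$, $1$ and $2d$. \qed

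We shall use the normalization
\begin{itemize}
\item[(S)] $|F|\le d$ on the unit sphere.
\end{itemize}

\section{Nonexistence of Negatively Curved Metrics}

Fix an integer $K$. The following condition says that the second derivatives of $F$ across a line are never close to having small rank.
\begin{itemize}
\item[(H)] For all orthonormal $x,v$, every unit vector $p\in\C^{K-1}$ and every subspace $A\subset E$ of codimension at most $K$, there is a unit vector $e\in A$ with $|\sum_{j=1}^{K-1}p_jg_j(e)|\ge d^{-2}$.
\end{itemize}

\begin{theo}\label{non}
Let $X$ be smooth, and let $200\sqrt d\,\log d\le K\le\min(d/2-1,\,n-3)$. Assume {\rm(S)} and {\rm(H)}, and assume that $\beta_0,\dots,\beta_{K-1}\in V^*$ are linearly independent at some point of $\PP(TX)$. Then $X$ has no Finsler metric of nonpositive curvature.
\end{theo}

The proof occupies the rest of this section. The assumptions force $d>10^6$, which we use freely.

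\medskip
{\bf First step: the weights.} Put $\nu=1/(4\sqrt d)$. For $2\le j\le K+1$ define
\[
\rho_j=\max(\mu_2/\mu_j,\ \nu),\qquad W_2=1,\qquad W_j=(1-\rho_j)W_{j-1}\quad(j\ge3).
\]
Let $J$ be the last index with $\mu_2/\mu_J\ge\nu$. In our range $\mu_j$ increases and $\mu_2/\mu_j\le4/j$, so $J\le16\sqrt d<K$. The product of the numbers
\[
1-\frac{\mu_2}{\mu_j}=\frac{(j-2)(d-j-1)}{j(d-j+1)}
\]
telescopes, and we get
\begin{equation}\label{weights}
W_J\ge J^{-2}\ge\frac1{256\,d},\qquad \frac14\le\frac{W_j}{W_{j-1}}\le1,\qquad W_K\le e^{-\nu(K-J)}\le e^4d^{-50}.
\end{equation}
On $\PP(TX)$ put
\[
q=\sum_{j=2}^KW_jm_j,\qquad \tilde q=\sum_{j=2}^KjW_jm_j\ge2q,\qquad \ell=W_K\mu_{K+1}m_{K+1},\qquad \lambda=d^{40}.
\]
By (S), Lemma~\ref{size} and (\ref{weights}) we have $\lambda\ell\le\frac14$. By (\ref{basic}),
\[
\Delta q=L(y)-|a|^2\tilde q,
\]
where $L(y)$ is the weighted sum of all terms of (\ref{basic}) except the last. It depends on $a$ only through $y=(y_1,\dots,y_K)$.

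We would like $y$ to take the value $y^*$ given by
\[
y^*_{j-1}=-\rho_j\sqrt{\mu_j}\,c_j\quad(2\le j\le J),\qquad y_j^*=0\quad(J\le j\le K).
\]
This is compatible with (\ref{adm}), because $\rho_2=1$. Now $L(y^*)-\ell$ is a linear combination of $m_2,\dots,m_K$. For $j\le J$ the coefficient of $W_jm_j$ is
\[
(1-\rho_j)\mu_j+(1-\rho_{j+1})\mu_{j+1}-\mu_j-\mu_{j+1}+2\rho_j\mu_j=\rho_j\mu_j-\rho_{j+1}\mu_{j+1}\le0 .
\]
For $J<j\le K$ it is at most
\[
\frac{\mu_j}{1-\nu}-\mu_j-\nu\mu_{j+1}\le\frac{\nu^2\mu_j}{1-\nu}\le\frac j8 .
\]
Hence
\begin{equation}\label{ideal}
L(y^*)\le\tfrac18\tilde q+\ell .
\end{equation}

{\bf Second step: the maximum principle.} To prescribe $y$ we need the $\beta_j$ to be independent. We enforce this with the barrier
\[
B=-\log|\beta_0\wedge\dots\wedge\beta_{K-1}|^2-\log|\beta_0|^2 .
\]
Along $\gamma$, let $\hat\beta_j(s)$ be the holomorphic covector obtained by replacing $x,v$ with $\gamma,\gamma'$ in the definition of $\beta_j$. Adding a multiple of $\gamma$ to $\gamma'$ does not change the exterior product of the $\hat\beta_j$. Therefore
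\[
\Bigl|\bigwedge\beta_j\Bigr|=\Bigl|\bigwedge\hat\beta_j\Bigr|\cdot|\gamma|^{-\sum(d-1-2j)}\,|\gamma\wedge\gamma'|^{-\sum j}.
\]
Also $\hat\beta_0'(0)=\sqrt{d-1}\,\beta_1$. Let $\beta_1^\perp$ be the part of $\beta_1$ orthogonal to $\beta_0$, and let $\Theta_a$ be the map of (\ref{wedge}) for the $\hat\beta_j$. Where $B$ is finite, (\ref{wedge}) gives
\[
\Delta B\le d^2(1+|a|^2)-\|\Theta_a\|^2-|\beta_1^\perp|^2/|\beta_0|^2 .
\]

Suppose now that $h$ is a Finsler metric of nonpositive curvature on $X$. The function
\[
\log(h/\omega)-\lambda q-d^{-3}B
\]
is upper semicontinuous on $\PP(TX)$ and is not identically $-\infty$. Fix a point $(x,v)$ where it is maximal; there $B$ is finite. Along a germ in $X$ through this point, the smooth function $\log\omega+\lambda q+d^{-3}B$ plus a constant touches the subharmonic function $\log h$ from above. So its Laplacian is nonnegative. This means that for every admissible $a$
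\begin{equation}\label{max}
0\le|a|^2-2+\lambda L(y)-\lambda|a|^2\tilde q+\frac{1+|a|^2}{d}-\frac{\|\Theta_a\|^2}{d^3}-\frac{|\beta_1^\perp|^2}{d^3|\beta_0|^2}.
\end{equation}

{\bf Third step: large values of $a$.} Let $A\subset E$ be the common kernel of $\beta_0,\dots,\beta_{K-1}$ in $E$. Take a unit vector $e\in A$, an admissible $a'$, and $a=a'+Re$ with $R>0$. Then $a$ is admissible and $y$ does not depend on $R$.

Let $0\ne p=(p_0,p')\in\C\times\C^{K-1}$. Evaluation at $e$ kills all $\beta_j$, so
\[
\Bigl|\Theta_a\Bigl(\sum p_j\beta_j\Bigr)\Bigr|\ge\Bigl|\sum p_j\hat\beta_j'(0)(e)\Bigr|=R\,\Bigl|\sum_{j\ge1}p_j\sqrt{2j}\,g_j(e)\Bigr|+O(1).
\]
Divide (\ref{max}) by $R^2$ and let $R\to\infty$. We obtain
\[
\lambda\tilde q+\frac{|\sum_{j\ge1} p_j\sqrt{2j}\,g_j(e)|^2}{d^3\,|\sum p_j\beta_j|^2}\le2 .
\]
Choosing $e$ by (H), we conclude that
\begin{equation}\label{nondeg}
\lambda q\le1,\qquad \Bigl|\sum p_j\beta_j\Bigr|\ge d^{-4}|p'|\quad\text{for all }p .
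\end{equation}
In particular $|\beta_1^\perp|\ge d^{-4}$.

Put $b=|\beta_0|$. This number may be extremely small, and we keep track of it. By Lemma~\ref{size}, $b\le3d^2$ and $b|p_0|\le|\sum p_j\beta_j|+3d^2|p'|$. With (\ref{nondeg}) this gives $b|p|\le5d^6|\sum p_j\beta_j|$. Thus the map $(\beta_0,\dots,\beta_{K-1}):V\to\C^K$ has a right inverse of norm at most $5d^6/b$.

\medskip
{\bf Fourth step: the contradiction.} By (\ref{weights}) and (\ref{nondeg}), $|y^*|^2\le d^2q/W_J\le256\,d^3/\lambda$. So there is $\tilde a\in V$ with
\[
\sqrt j\,\beta_{j-1}(\tilde a)=y_j^*\quad(1\le j\le K),\qquad |\tilde a|\le d^{-12}/b .
\]
Write $\tilde a=a_0+\xi x+\zeta v$ with $a_0\in E$. Since $\dim A\ge2$, there is a unit vector $a_1\in A$ orthogonal to $a_0$. We take $a=a_0+a_1$, so that $1\le|a|^2\le1+d^{-24}/b^2$. By (\ref{gauge}),
\[
y_j-y_j^*=-\xi\sqrt{\mu_j}\,c_{j-1}-\zeta jc_j .
\]
This vanishes for $j=1$, so $a$ is admissible. Moreover
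\[
\sum_{j=2}^KW_j|y_j-y_j^*|^2\le\eta^2q,\qquad \eta=\sqrt2\,d\,|\tilde a| .
\]
By (\ref{weights}) we also have $\sum_{j=2}^KW_j|\sqrt{\mu_{j+1}}\,c_{j+1}+y_j^*|^2\le4d^2q+\ell$. Since $\lambda q\le1$ and $\lambda\ell\le1$, the Cauchy--Schwarz inequality yields
\[
\lambda\bigl(L(y)-L(y^*)\bigr)\le\eta^2+2\eta\sqrt{4d^2+1}+2d\eta\le\frac14+50d^2\eta^2\le\frac14+\frac{100}{d^{20}b^2}.
\]
Insert this and (\ref{ideal}) in (\ref{max}). The terms containing $\tilde q$ have a nonpositive sum, because $|a|\ge1$. What remains gives
\[
0\le\Bigl(-1+\frac2d+\frac14+\frac14\Bigr)+\frac{2d^{-24}+100\,d^{-20}-d^{-11}}{b^2}.
\]
Both summands are negative. This proves Theorem~\ref{non}. \qed

\section{Construction of Negatively Curved Metrics}

We now assume that $F$ has its average size near every point of every line:
\begin{itemize}
\item[(G)] For all orthonormal $x,v,e$ one has
\[
\sum_{j=1}^Km_j\ge\frac K2,\qquad\sum_{j=0}^Km_j\le2K,\qquad\sum_{j=0}^K|\beta_j(e)|^2\le2K .
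\]
\end{itemize}

\begin{theo}\label{exist}
Let $X$ be smooth and assume {\rm(G)} with $1\le K\le\sqrt d/400$. Put
\[
u=16\sum_{i=1}^K\frac{K+1-i}{K\mu_i}\,(m_0+\dots+m_{i-1}).
\]
\begin{itemize}
\item[a)] A constant multiple of $e^u\omega$ has curvature at most $-1$ on $X$.
\item[b)] $\PP_n\setminus X$ has a smooth complete Finsler metric of curvature at most $-1$ which dominates a positive multiple of $\omega$.
\end{itemize}
\end{theo}

\pf a) Put $w_i=(K+1-i)/(K\mu_i)$ and $W_j=\sum_{j<i\le K}w_i$, so that $u=16\sum W_jm_j$. Summing (\ref{flux}) by parts and dropping the terms $|y_j|^2$, we get
\[
\frac{\Delta u}{16}\ge-m_0+\frac1K\sum_{i=1}^Km_i-2\sum_{i=2}^Kw_i\sqrt{\mu_i}\,|y_{i-1}||c_i|-|a|^2\sum_jjW_jm_j .
\]
Here $\mu_i\ge id/2$. Hence $w_i\sqrt{\mu_i}\,|y_{i-1}|\le\sqrt{2/d}\;|\beta_{i-2}(a)|$ and $jW_j\le\frac2dj\log\frac Kj\le\frac Kd$. By (G) the right hand side is at least
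\[
-m_0+\frac12-\frac{6K}{\sqrt d}|a|-\frac{2K^2}{d}|a|^2 .
\]
With (\ref{FS}) we obtain, for every germ (\ref{normal}) in $\PP_n$,
\begin{equation}\label{pos}
\Delta\log(e^u\omega)\ge\tfrac12|a|^2+5-16m_0 .
\end{equation}
On $X$ we have $m_0=0$. Since $u$ is bounded, a) follows.

b) We have to compensate for the term $-16m_0$. Off $X$ put $\alpha=c_1/c_0$ and $t=|\alpha|^2$. By (\ref{expand}) there is a number $P$ such that, modulo $s^2$ and $\bar s^2$,
\[
\alpha(s)=\alpha+Ps-\sqrt d\,\bar s+(1-\tfrac12|a|^2)\alpha|s|^2 .
\]
Let $\theta(t)$ satisfy $\theta'>0$ and $\sigma:=1+t\theta''/\theta'>0$. Then
\[
\Delta\theta=\theta'\bigl(|P|^2+d+(2-|a|^2)t\bigr)+\theta''\,|\bar\alpha P-\sqrt d\,\alpha|^2 .
\]
Minimizing over $P$ gives
\begin{equation}\label{theta}
\Delta\theta\ge d\,\theta'\,\frac{2\sigma-1}{\sigma}-t\theta'|a|^2 .
\end{equation}

First take $\theta(0)=0$ and $\theta'=\bigl(4(1+R)\sqrt{d+t}\bigr)^{-1}$, where $R=\sqrt{1+t}$. Then $t\theta'\le\frac14$, $\ 0\le\theta\le\frac14\log(1+t)$, and
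\[
\sigma=\frac1{2R}+\frac d{2(d+t)}\le1,\qquad 2\sigma-1=\frac1R-\frac t{d+t},\qquad \frac{2\sigma-1}{\sigma}\ge\frac1R-\frac{2t}d .
\]
By (G), $16m_0\le32K/(1+t)$. For $t\le d$ this is at most $\sqrt d/(12(1+t))\le d\,\theta'/R$. For $t\ge d$ it is at most $\frac12$. Thus (\ref{theta}) gives $\Delta\theta\ge16m_0-1-\frac14|a|^2$.

Let $\varphi=-\log m_0+{\rm const}$, with the constant chosen so that $\varphi\ge d$. Then $\Delta\varphi=d$ and $|\partial\varphi/\partial s|^2=d\cdot t$. Put
\[
h_1=e^{u+\theta-\varphi/d}\,\omega,\qquad h_2=e^u\omega,\qquad h_3=\frac{1+t/d}{\varphi^2}\,\omega .
\]
The last one is a Poincar\'e type term as in \cite{CG}. By (\ref{pos}),
\[
\Delta\log h_1\ge3,\qquad \Delta\log h_2\ge5-16m_0 .
\]
Applying (\ref{theta}) to $\log(1+t/d)$ gives $\Delta\log(1+t/d)\ge-1-|a|^2$. Therefore
\[
\Delta\log h_3\ge-5+\frac{2d\cdot t}{\varphi^2}\ge h_3-6,\qquad h_3\,\Delta\log h_3\ge\tfrac12h_3^2-18 .
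\]

Let $h=h_1+\eta h_2+\eta^2h_3$ with $\eta>0$ small. We claim that $h_1\Delta\log h_1+\eta h_2\Delta\log h_2\ge\eta$. Where $m_0\le\frac14$ this holds because $u\ge0$. Where $m_0\ge\frac14$ the function $\varphi$ is bounded, so $h_1$ is bounded below, and the claim holds for small $\eta$. Now (\ref{sum}) gives
\[
h\,\Delta\log h\ge\eta-18\eta^2+\tfrac12\eta^2h_3^2 .
\]
On the other hand $h_1\le{\rm const}\cdot h_3$, so $h$ is comparable to $\omega+h_3$. Hence $\Delta\log h\ge c\,h$ for some $c>0$. Finally $h_3$ dominates a multiple of $|\partial\log\varphi|^2$, and $\varphi\to\infty$ at $X$. So $h$ is complete. \qed

We turn to jets of order $k\ge2$. Let $Y_0=\PP_n,Y_1,Y_2,\dots$ be the Demailly--Semple tower, with its distributions $V_i$ and $Y_{i+1}=\PP(V_i)$ (cf.\ \cite[\S\S5--7]{De}). By a {\it $k$-jet metric} on $X$ we mean a continuous positive function $h$ on the $k$-jets of immersed germs in $X$ which transforms like $|\gamma'|^2$ under changes of parameter, and which is bounded as a metric on ${\cal O}_{Y_k}(-1)$. Curvature at most $-1$ is defined as before. The Ahlfors--Schwarz lemma still applies, since $\log h$ is bounded above near the critical points of a disc.

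Put $f=|F|^2/|\cdot|^{2d}$. We replace lines by the curves
\[
P(t)=x+tv+t^2a_2+\dots+t^ka_k,\qquad a_i\in E .
\]
Every immersed $k$-jet is represented by such a {\it model}, which is unique up to the phases of $x$ and $v$. The analogue of (G) is:
\begin{itemize}
\item[(G$_k$)] For all models with $|a_i|\le M_k$ and all $w\in E$ with $|w|\le d^{-1/2}$, the mean of $f(P(t)+w)$ over $|t|<r$ lies between $\frac12$ and $2$.
\end{itemize}

\begin{theo}\label{jets}
There are constants $M_k,\delta_k>0$, depending only on $k$, with the following property. Let $X$ be smooth, $d\ge4$ and $\sqrt d\,r^{k+1}\le\delta_k$, and assume {\rm(S)} and {\rm(G$_k$)}. Then $X$ has a $k$-jet metric of curvature at most $-1$ which dominates a positive multiple of $\omega$.
\end{theo}

\pf All constants below depend only on $k$.

{\it Background metrics.} Put $\omega_0=\omega$ and $\omega_{i+1}=\Delta\log\omega_i+C_i\omega_i$ for $0\le i<k$. The curvature of a Hermitian metric $\omega_i$ on $V_i$ is positive along the fibres of $Y_{i+1}\to Y_i$. So for large $C_i$ the form $\omega_{i+1}$ is a Hermitian metric on $V_{i+1}$, and $\omega_{i+1}\ge\omega_i$. The construction is unitarily invariant, and each jet involved lies in a linear subspace of dimension at most $k+1$. Hence the $C_i$ can be chosen independently of $n$.

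Choose $\varepsilon_0,\dots,\varepsilon_{k-1}>0$ with sum $1$ and $C_i\varepsilon_i\le\varepsilon_{i-1}$. For $\varepsilon>0$ and $M\ge1$ put
\[
h_0=\prod\omega_i^{\varepsilon_i},\qquad \rho=\omega_{k-1}/\omega,\qquad h_\infty=(\rho/M)^\varepsilon h_0 .
\]
If $\varepsilon$ is small, then $\Delta\log h_0$ and $\Delta\log h_\infty$ are both at least $2c\,\omega_k-C_0\omega$ for some $c>0$. Fix $M$ so large that $\Delta\log h_\infty\ge c\,\omega_k$ where $\rho\ge M/2$, and put $M'=3^{1/\varepsilon}M$.

The function $1/\rho$ is continuous on $Y_k$ and vanishes exactly at the singular jets. So on $\{\rho\le2M'\}$ the coefficients of the model are bounded by a constant $M_k$. On this set $\omega_k\ge c'(1+|a_{k+1}|^2)\,\omega$, where $a_{k+1}$ is the next coefficient of the germ.

{\it The weight.} For $|t|<r$ let $G(t)=\log(r^2/|t|^2)+|t|^2/r^2-1\ge0$. This function and its gradient vanish on $|t|=r$, and $G_{t\bar t}=r^{-2}-\pi\delta_0$. For a $k$-jet with model $P$ put
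\[
q=\int_{|t|<r}f(P(t))\,G(t)\,dA(t).
\]
Treat $|t|<r/d^2$ with (S) and the rest of the disc with (G$_k$). On $\{\rho\le2M'\}$ this gives
\begin{equation}\label{qsmall}
\int f(P)(1+G)\,dA=O(r^2\log d).
\end{equation}
We claim that on the same set, at points of $X$,
\begin{equation}\label{qjet}
\Delta q\ge\frac\pi2-O\bigl(r^2\log d+\sqrt d\,r^{k+1}\bigr)(1+|a_{k+1}|^2).
\end{equation}

We compare $\Delta q$ with $r^{-2}\int f(P)\,dA$, which is at least $\pi/2$. Since $\Delta q$ is a Hermitian form in $(1,a_{k+1})$, it suffices to bound the difference for the germs $\gamma(s)=P(s)+s^{k+1}a_{k+1}$ in $\PP_n$ with $|a_{k+1}|\le1$.

Let $P_s$ be the model of $\gamma$ at $s$. Write $[P_s(t)]=[P(\tau)+w]$, where $w$ lies in the span $E_0$ of $a_2,\dots,a_{k+1}$. Choose the phase of $t$ so that $\partial_t\tau>0$ at $t=0$. The functions $\tau(s,t)$ and $w(s,t)$ are holomorphic in $t$ and real analytic in $s$, with uniform bounds near $(0,0)$. They satisfy
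\[
\tau(0,t)=t,\quad w(0,t)=0,\quad \tau(s,0)=s,\quad \partial_t\tau(s,0)=\omega(\gamma'(s))^{-1/2}=1+O(|s|^2).
\]
Since $P_s$ osculates $\gamma$, the difference $w-\tau^{k+1}a_{k+1}$ is divisible by $t^{k+1}$. So at $s=0$
\[
\tau_s=1+O(t^2),\quad\tau_{\bar s}=O(t^2),\quad\tau_{s\bar s}=O(t),\quad w_s,\,w_{\bar s},\,w_{s\bar s}=O(t^k).
\]
Put $\Phi(\tau,w)=f(P(\tau)+w)$. By the chain rule,
\[
\Delta\bigl(f(P_s(t))\bigr)=\Phi_{t\bar t}+O(t^2)\nabla_t^2\Phi+O(t)\nabla_t\Phi+O(t^k)(\nabla_t\nabla_w\Phi+\nabla_w\Phi)+O(t^{2k})\nabla_w^2\Phi ,
\]
where the coefficients are smooth and vanish to the orders shown.

For $j=1,2$, the quantity $|\nabla_w^j\Phi(t,0)|$ is at most a constant times $d^{j/2}$ times the mean of $\Phi(t,\cdot)$ over the ball $|w|\le d^{-1/2}$ in $E_0$. Indeed, with $z=P(t)$, the function $\Phi(t,\cdot)$ is the squared modulus of the holomorphic function $F(z+w)/\langle z+w,z/|z|\rangle^d$ times a positive factor. On this ball the factor is bounded below, and its $j$-th derivatives are $O(d^{j/2})$. So Cauchy's estimates apply. By (G$_k$) it follows that $\int|\nabla_w^j\Phi|\,dA=O(d^{j/2}r^2)$.

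Now multiply by $G$, integrate, and move all $t$-derivatives off $\Phi$. The first term gives $r^{-2}\int f(P)\,dA-\pi f(x)$, and $f(x)=0$. The next two are controlled by (\ref{qsmall}). Since $|t|^{k-1}(1+G)=O(r^{k-1})$, the remaining terms give $O(\sqrt d\,r^{k+1}+d\,r^{2k+2})$. This proves (\ref{qjet}).

{\it Gluing.} If $\delta_k$ is small, so is $r^2\log d$. Put $h_1=e^{C_0q}h_0$. By (\ref{qsmall}) and (\ref{qjet}), on $\{\rho\le2M'\}$ we have $h_0\le h_1\le2h_0$, and $\Delta\log h_1\ge c\,\omega_k$ along germs in $X$. Moreover $h_1>h_\infty$ for $\rho<M$, and $h_\infty>h_1$ for $M'\le\rho\le2M'$. So $\max(h_1,h_\infty)$, continued by $h_\infty$, is a $k$-jet metric $h$ with
\[
\omega\le h\le2\omega_{k-1},\qquad \Delta\log h\ge c\,\omega_k\ge\tfrac c2\,h .
\]
\qed

\section{Application to Random Hypersurfaces}

Let $F=\sum_{|I|=d}\binom dI^{1/2}\xi_Iz^I$, where the $\xi_I$ are independent standard complex Gaussians. This law is unitarily invariant and induces the Fubini--Study volume on the projective space of equations. For fixed orthonormal $x,v,e$, the numbers $c_j$ and $\beta_j(e)$ are independent standard Gaussians. The $g_j$ are independent random quadrics on $E$, with the law just described for degree two.

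\begin{prop}\label{random}
There are absolute constants $C,n_0$ and constants $C_k$ such that each of the following holds with probability at least $1-e^{-n}$.
\begin{itemize}
\item[a)] {\rm(S)} and {\rm(G)}, if $K=\lceil Cn\log d\rceil<d$.
\item[b)] {\rm(S)} and {\rm(H)}, if $K=\lfloor n/10\rfloor$, $n\ge n_0$ and $n\le d\le n^2$.
\item[c)] {\rm(S)} and {\rm(G$_k$)}, if $\sqrt d\,r^{k+1}=\delta_k$ and $d\,r^2\ge C_kn\log d$.
\end{itemize}
\end{prop}

\pf We use nets and Bernstein's inequality (cf.\ \cite{Ve}). The unit sphere has a $1/(6d)$-net with at most $(13d)^{2n+2}$ points. By the gradient bound in Lemma~\ref{size}, $\sup|F|$ is at most twice its maximum on the net. At each point, $|F|>d/2$ has probability $e^{-d^2/4}$. So in all three cases (S) fails with probability at most $\frac12e^{-n}$.

Assume (S). If a unitary map $U$ is within $\delta$ of the identity, then $|F\circ U-F|\le3d^2\delta$ on the sphere. By Lemma~\ref{size}, the quantities in (G) and (H) are therefore Lipschitz in the frame, with constant $d^{O(1)}$; in (H) the subspace $A$ is moved by $U$. The dependence on $p$ in (H), and on the parameters in (G$_k$), is Lipschitz in the same sense. Hence it suffices to prove the inequalities, with some room to spare, on a net with $d^{O(n)}$ points. In c) the implied constant depends on $k$.

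a) At a point of the net, each sum in (G) consists of $K$ or $K+1$ independent exponential variables of mean one. It differs from its mean by more than $K/4$ with probability at most $2e^{-cK}$. For large $C$ this outweighs the size of the net.

b) Fix $x,v,p$, and let $Q=\sum p_jg_j$. This quadric has the same law as each $g_j$. Suppose that $|Q|\le2d^{-2}$ on the unit vectors of some subspace $A$ of codimension at most $K$. By polarization, the matrix of $Q$ is then within $2d^{-2}$, in operator norm, of a matrix of rank at most $2K$.

Take an off-diagonal block of size $m\times m$, where $m=\lfloor(n-1)/2\rfloor$, and multiply it by $\sqrt2$. Its entries are independent standard Gaussians, and it is within $3d^{-2}$ of a matrix of rank at most $2K$. In the latter choose a basis of columns of maximal volume. Every column is a combination of these with coefficients of modulus at most one. So in the Gaussian block there are at most $2K$ columns whose span is within $3(2K+1)d^{-2}\le\frac12$ of every other column.

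A standard Gaussian vector in $\C^l$ has norm at most $\frac12$ with probability at most $4^{-l}$. Our event therefore has probability at most $2^m4^{-(m-2K)^2}\le e^{-cn^2}$. For large $n$ this outweighs $d^{O(n)}$.

c) Fix $P$ and $w$, and put $z(t)=P(t)+w$. We may assume that $r$ is so small that $|z(t)|\le2$. The Gaussian variables $F(z(t))/|z(t)|^d$ have variance one, and their covariances have modulus at most $\exp(-cd|t-t'|^2)$. For normalized area on the disc, the covariance operator has trace one. By Schur's test its norm is $O(1/(d\,r^2))$. The mean of $f(z(t))$ is a sum of independent exponential variables weighted by the eigenvalues. So it differs from $1$ by more than $\frac14$ with probability at most $2\exp(-c'd\,r^2)$, which suffices for large $C_k$. \qed

\section{Negative Curvature Versus Hyperbolicity}

\begin{theo}\label{MT}
There are absolute constants $C,c>0$ such that for $n\ge3$ a random hypersurface $X\subset\PP_n$ of degree $d$ has the following properties with probability at least $1-e^{-n}$.
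\begin{itemize}
\item[a)] If $d\ge Cn^2\log^2n$, then $X$ has a real analytic Finsler metric of curvature at most $-1$. Its complement has a smooth complete Finsler metric of curvature at most $-1$ which dominates a positive multiple of $\omega$.
\item[b)] If $n\le d\le cn^2/\log^2n$, then $X$ has no Finsler metric of nonpositive curvature. Its complement has no Finsler metric of curvature at most $-1$ which dominates a positive multiple of $\omega$.
\end{itemize}
\end{theo}

\pf Almost surely $X$ is smooth. In case a), the number $K$ of Proposition~\ref{random}~a) is at most $\sqrt d/400$ if $C$ is large. So Theorem~\ref{exist} applies.

In case b), take $c$ so small that the assumption forces $n\ge n_0$ and that $K=\lfloor n/10\rfloor$ satisfies the inequalities of Theorem~\ref{non}. It remains to check the independence of the $\beta_j$. The pairs consisting of a form $F$ and a point of $\PP(T\PP_n)$ with $c_0=c_1=0$ make up a vector bundle over $\PP(T\PP_n)$, hence an irreducible variety. This variety dominates the space of forms, and $\beta_0,\dots,\beta_{K-1}$ are independent on a nonempty Zariski open part of it. So for almost every $F$ they are independent at some point of $\PP(TX)$. Now apply Proposition~\ref{random}~b), Theorem~\ref{non} and Lemma~\ref{boundary}. \qed

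\begin{theo}\label{MT2}
For every $k\ge2$ there is a constant $C_k$ with the following property. If $n\ge3$ and $d\ge C_k(n\log n)^{1+1/k}$, then with probability at least $1-e^{-n}$ a random hypersurface of degree $d$ in $\PP_n$ has a $k$-jet metric of curvature at most $-1$ which dominates a positive multiple of $\omega$.
\end{theo}

\pf For $\sqrt d\,r^{k+1}=\delta_k$, the number $d\,r^2$ is a constant multiple of $d^{k/(k+1)}$. So Proposition~\ref{random}~c) and Theorem~\ref{jets} apply, after enlarging $C_k$. \qed

\begin{cor}\label{cor}
Let $n$ be large and $2n+1\le d\le cn^2/\log^2n$. There is an open set of equations, of probability at least $1-e^{-n}$, on which $X$ is hyperbolic, $\PP_n\setminus X$ is complete hyperbolic and hyperbolically embedded, and the conclusions of Theorem~\ref{MT}~b) hold.

If moreover $d\ge C_2(n\log n)^{3/2}$, then with probability at least $1-2e^{-n}$ the least order of a negatively curved jet metric on $X$ is exactly two.
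\end{cor}

\pf By \cite[Theorem 1.1]{GHX1}, almost every $X$ is hyperbolic and has hyperbolic complement. By Green's theorem \cite{Gre} the complement is then complete hyperbolic and hyperbolically embedded. These properties persist under small changes of $F$ (cf.\ \cite{Br}, \cite{Za}). The hypotheses of Theorem~\ref{non} define a semialgebraic set of forms, which has the same measure as its interior. This proves the first assertion. The second follows from Theorems~\ref{MT} and~\ref{MT2}. \qed

These hypersurfaces are simply connected, and all their small deformations are again hypersurfaces. In the range of the second assertion the hyperbolicity of $X$ follows from Theorem~\ref{MT2}, so that \cite{GHX1} is not needed to obtain examples.

\begin{rem}\label{alg}\rm
If $X$ has a Finsler metric of negative curvature, then there is $\varepsilon>0$ such that $2g-2\ge\varepsilon\deg\Gamma+\kappa$ for every irreducible curve $\Gamma\subset X$ \cite[\S8]{De}. Here $g$ is the geometric genus, and $\kappa$ counts the zeros of the differential of the normalization map. Demailly's examples violate this inequality.

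On a very general hypersurface, the normal sheaf of the normalization map twisted by ${\cal O}(1)$ is generically generated by its sections (cf.\ \cite{Cl}, \cite{Vo}). So the normal sheaf modulo torsion has degree at least $-(n-2)\deg\Gamma$. This reads
\[
2g-2\ge(d-2n+1)\deg\Gamma+\kappa .
\]
Thus almost all hypersurfaces in Corollary~\ref{cor} satisfy Demailly's condition. It is therefore not sufficient for negative curvature.
\end{rem}

Three questions remain open here. The two bounds in Theorem~\ref{MT} differ by a factor of order $\log^4n$. We do not know whether the exponent $1+1/k$ is optimal for $k\ge2$. Finally, our statements hold with high probability; we do not prove the Zariski open form of the Kobayashi--Zaidenberg conjecture, nor decide whether a Zariski general hypersurface of large degree is negatively curved.

\end{document}
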